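\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{numfirst}{3mm}{1mm}{\itshape}{}{\bfseries}{.}{ }{\thmnumber{(#2) }\thmname{#1}}
\newtheoremstyle{numdef}{3mm}{1mm}{\normalfont}{}{\bfseries}{.}{ }{\thmnumber{(#2) }\thmname{#1}}
\theoremstyle{numfirst}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{numdef}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}\newcommand{\Gm}{\mathbb G_m}
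\newcommand{\fm}{\mathfrak m}\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}\newcommand{\fU}{\mathfrak U}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Trd}{Trd}\DeclareMathOperator{\Ho}{H}

\title[Lattices in convergent isocrystals]{A parity obstruction for lattices in convergent isocrystals on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every odd characteristic we construct a convergent isocrystal of rank two on a smooth projective surface that is not isogenous to any locally free crystal. This answers a question left open by Esnault and Shiho, in the smallest possible rank and dimension. No compatibility with Frobenius is required of the crystal. The obstruction is global, since locally free lattices exist on the members of an open covering.
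\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An \emph{isocrystal} on a smooth variety $X$ of characteristic $p$ is a crystal of finite presentation up to isogeny. A \emph{lattice} of it is a $p$-torsion free crystal in its isogeny class. The value of a crystal on a $p$-adic lift of $X$ becomes locally free after inverting $p$, so it is natural to ask whether a locally free lattice can always be found. The case of most interest is that of a convergent isocrystal on a projective variety. It is left open in the work of Esnault and Shiho on de Jong's conjecture \cite{ES18}, \cite{ES19}.

We show that the answer is negative in this case. Over every uncountable algebraically closed field of odd characteristic there is a smooth projective surface carrying a convergent isocrystal of rank $2$ without a locally free lattice (Theorem \ref{THM:main}). Over $\overline{\FF}_p$ we obtain such an isocrystal on a smooth projective threefold (Corollary \ref{COR:threefold}). Our isocrystals are isomorphic to their second Frobenius pullback, but we exclude \emph{all} locally free lattices, including those not stable under any power of Frobenius.

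\medskip

Throughout, $k$ is an algebraically closed field of characteristic $p>2$, $W$ is its ring of Witt vectors, and $F$ is the absolute Frobenius. A \emph{surface} is smooth, connected and projective over $k$. Crystals are of finite presentation and relative to $W$.

\medskip

The double dual of a lattice is again a lattice, and it is locally free outside a closed subset of codimension $\geq 2$. It is locally free everywhere if $X$ is a curve or if the rank is one. Thus rank $2$ on a surface is the first case that can fail. Local freeness matters when an isocrystal is studied through the reduction modulo $p$ of a lattice. For instance, Esnault and Shiho prove that the crystalline Chern classes of this reduction vanish if the lattice is locally free, and they deduce cases of de Jong's conjecture \cite{ES19}.

A convergent isocrystal usually has many lattices, and their singular points can be moved by elementary modifications in the sense of Langton \cite{Lgt75}. We show that in rank $2$ the number of singular points, counted with suitable multiplicities, can nevertheless have constant parity if the intersection form of the surface is even. The model for this is the congruence $c_3\equiv c_1c_2 \bmod 2$ for reflexive sheaves of rank $2$ on $\PP^3$, where $c_3$ counts the singular points \cite{Har80}. Most of the work lies in finding an example where the parity is odd.

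\medskip

The parity statement is proved in Section \ref{SEC:parity}. In Section \ref{SEC:extension} we compute the singularities that a crystal acquires when a $(-1)$-curve is blown down. In Section \ref{SEC:shimura} we choose a compact quaternionic Shimura surface on which each of the two families of supersingular curves has an odd number of members. In Section \ref{SEC:cover} we use its ring of modular forms to construct a cover on which these curves lift to disjoint $(-1)$-curves, in such a way that their contraction has even intersection form. The last section combines these results.

\section{The parity of reflexive lattices}\label{SEC:parity}

In this section we compare the singularities of different lattices in an isocrystal of rank $2$ on a surface $X$.

A \emph{lift} of a connected affine open subset $U=\Spec\bar A$ is a $p$-adically complete flat $W$-algebra $A$ with $A/pA=\bar A$. It is a regular domain of dimension $3$, and its maximal ideals are the closed points of $U$. Evaluation at $A$ identifies crystals on $U$ with finite $A$-modules carrying an integrable, topologically quasi-nilpotent connection \cite[\S 6]{BO78}. Kernels, cokernels and intersections of crystals are formed on these modules. Any two lifts of $U$ are isomorphic, compatibly with the values of a given crystal. We write $\bar M$ for the value of a crystal $M$ on $X$ itself. It is a coherent sheaf with a connection.

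\begin{defi}
A crystal $M$ is \emph{reflexive} if its values $M(A)$ on lifts are reflexive modules. For such a crystal and a closed point $x\in U$ we put
\[
\lambda_x(M)=\len\Ext^1_A(M(A),A)_x,\qquad \lambda(M)=\sum_{x\in X}\lambda_x(M).
\]
Two reflexive crystals $M'\subset M$ of rank $2$ are \emph{adjacent} if $pM\subset M'$ and the $\cO_X$-module $M/M'$ has rank $1$.
\end{defi}

A reflexive $A$-module is free at all primes of height $\leq2$ and has projective dimension $\leq 1$. So $\lambda(M)$ is finite, and it vanishes if and only if $M$ is locally free.

\begin{lem}\label{LEM:local}
Let $M'\subset M$ be adjacent, and put $G=M/M'$ and $K=M'/pM$. Then $G$ and $K$ are torsion free $\cO_X$-modules of rank $1$, and for every closed point $x$
\[
\lambda_x(M')-\lambda_x(M)=\len(G^{\vee\vee}/G)_x-\len(K^{\vee\vee}/K)_x .
\]
\end{lem}
\begin{proof}
The sheaves $\bar M$ and $\bar M'$ are torsion free by reflexivity. They contain $K$ and $pM/pM'\simeq G$ respectively, which gives the first assertion.

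Now evaluate on a lift and localize at $x$, keeping the notation. Since $A$ is factorial, there is an alternating form on $M$ that identifies $M$ with $M^\vee$. At primes of height $1$ one checks that $p^{-1}$ times this form identifies $M'$ with $M'^\vee$. Hence $M'^\vee/M^\vee\simeq p^{-1}M'/M\simeq K$. We apply $\Hom_A(-,A)$ to $0\to M'\to M\to G\to0$ and use $\Ext^{r+1}_A(G,A)\simeq\Ext^r_{\bar A}(G,\bar A)$. This gives an exact sequence
\[
0\to K\to\Hom_{\bar A}(G,\bar A)\to\Ext^1_A(M,A)\to\Ext^1_A(M',A)\to\Ext^1_{\bar A}(G,\bar A)\to0 .
\]
The second term is free of rank $1$ over $\bar A$ and contains $K$ with finite colength, so it equals $K^{\vee\vee}$. The last term is $\Ext^2_{\bar A}(G^{\vee\vee}/G,\bar A)$, which has the same length as $G^{\vee\vee}/G$. Counting lengths gives the formula.
\end{proof}

We call a surface \emph{even} if every line bundle on it has even self-intersection.

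\begin{prop}\label{PROP:parity}
Let $X$ be an even surface and $\cE$ an isocrystal of rank $2$ on $X$. Suppose that $\cE$ has adjacent reflexive lattices $M_1\subset M_2$ such that $\det\bar M_1$ is trivial and both $\lambda(M_1)$ and $\lambda(M_2)$ are odd. Then $\lambda(L)$ is odd for every reflexive lattice $L$ of $\cE$. In particular, $\cE$ has no locally free lattice.
\end{prop}
\begin{proof}
We first join $M_1$ to $L$ by a chain of adjacent lattices. All lattices agree after inverting $p$. Hence inclusions between reflexive lattices can be checked over the discrete valuation ring $A_{(p)}$. After multiplying $L$ by a power of $p$, there is a basis $e_1,e_2$ of $M_1$ over this ring such that $e_1,p^ne_2$ is a basis of $L$, with $n\geq0$. The lattices $L_j=M_1\cap p^{j-n}L$, $0\leq j\leq n$, are reflexive and have bases $e_1,p^je_2$ over $A_{(p)}$. So $L_0=M_1$, $L_n=L$, and $L_{j+1}\subset L_j$ are adjacent.

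For any adjacent pair $M'\subset M$ there are exact sequences
\[
0\to K\to\bar M\to G\to0,\qquad 0\to G\to\bar M'\to K\to0 .
\]
Thus the reductions of all reflexive lattices of $\cE$ have the same class in $K_0(X)$. In particular they have trivial determinant and a common second Chern number $c$. Write $K=\cA\otimes\cI$ and $G=\cA^{-1}\otimes\cJ$, where $\cA$ is invertible and $\cI,\cJ$ are ideals of finite colength. Then
\[
c=-\cA^2+\len(\cO_X/\cI)+\len(\cO_X/\cJ).
\]
As $\cA^2$ is even, Lemma \ref{LEM:local} yields $\lambda(M')-\lambda(M)\equiv c \bmod 2$. Applied to $M_1\subset M_2$, this shows that $c$ is even. Applied to the chain $(L_j)$, it then shows that $\lambda(L)\equiv\lambda(M_1)\bmod2$.
\end{proof}

\section{Extending crystals across contracted curves}\label{SEC:extension}

Here we produce reflexive crystals with known $\lambda_x$. Let $\tilde X\to X$ be the blow-up of a surface in a closed point $x$, with exceptional curve $E$. For a lift $A$ of an affine neighborhood $U$ of $x$, let $\fU^*\subset\Spf A$ be the open formal subscheme supported on $U-\{x\}$. Since each $A/p^nA$ is Cohen--Macaulay of dimension $2$, we have $\Gamma(\fU^*,\cO)=A$.

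Let $H$ be a crystal on $\tilde X$. We say that a crystal $M$ on $X$ is the \emph{direct image} of $H$ if it agrees with $H$ over $X-\{x\}$ and $M(A)=\Gamma(\fU^*,H)$ for small $U$. In this case, for any crystal $N$ on $X$, every morphism $N\to M$ over $X-\{x\}$ extends uniquely to $X$. The notion is local on $X$, and we also use it for blow-ups in finitely many points.

The first part of the next proposition is a crystalline version of the descent of vector bundles that are trivial along an exceptional curve, as used by Schr\"oer and Vezzosi \cite{SV04} and by Gross \cite{Gro12}.

\begin{prop}\label{PROP:extension}
Let $H$ be a locally free crystal of rank $2$ on $\tilde X$ such that the vector bundle $\bar H|_E$ is trivial.
\begin{enumerate}
\item The direct image $M$ of $H$ exists and is locally free.
\item Let $pH\subset H'\subset H$ be a subcrystal such that $H/H'$ is an invertible $\cO_{\tilde X}$-module, of degree $n$ on $E$. Then the direct image $M'$ of $H'$ exists and is reflexive, and $\lambda_x(M')=n^2$.
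\end{enumerate}
\end{prop}
\begin{proof}
(1) Shrink $U$ so that the maximal ideal of $x$ in $A$ is $\fm=(p,t_1,t_2)$. Let $B$ be the blow-up of $\Spec A$ in $(t_1,t_2)$. Its $p$-adic completion is a smooth lift of the preimage of $U$ in $\tilde X$. By Grothendieck's existence theorem, the value of $H$ on this lift comes from a vector bundle $\cV$ on $B$.

The fiber of $B$ over $\fm$ is $E\simeq\PP^1$. The sheaves $\fm^r\cV/\fm^{r+1}\cV$ are quotients of trivial bundles on $E$, so their first cohomology vanishes. By the theorem on formal functions, a basis of $\cV|_E$ lifts to global sections of $\cV$. After shrinking $U$, these sections form a basis of $\cV$. Hence $\Gamma(\fU^*,H)$ is a free $A$-module of rank $2$. It inherits an integrable connection from $\fU^*$. This connection is topologically quasi-nilpotent, because that can be checked modulo $p$ on a dense open subset.

(2) The module $\Gamma(\fU^*,H')$ is the kernel of $M(A)\to\Gamma(U-\{x\},H/H')$. It is a horizontal submodule of $M(A)$ and so defines the direct image $M'$. The quotient $G=M/M'$ is a torsion free $\cO_X$-module of rank $1$. Therefore $M'$ is reflexive and adjacent to $M$, and the kernel $K$ of $\bar M\to G$ is reflexive.

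Over a neighborhood of $x$ we have $H/H'\simeq\cO(-nE)$. The basis constructed in (1) maps to two functions $f_1,f_2\in\cO_{X,x}$ that generate $\cO(-nE)$ along $E$. This means that their initial forms have degree $n$ and are coprime. So the ideal $G_x=(f_1,f_2)$ has colength $n^2$, and Lemma \ref{LEM:local} applies.
\end{proof}

\section{Shimura surfaces with an odd number of supersingular curves}\label{SEC:shimura}

The purpose of this section is to supply the crystals from which we start (Proposition \ref{PROP:shimura}). Their geometry is standard. What needs care is the choice of the arithmetic data, which controls a parity. Indices $i$ are taken modulo $2$.

\begin{lem}\label{LEM:zeta}
Let $\ell\equiv5\bmod 8$ be a prime and $K=\QQ(\sqrt\ell)$. Then $\zeta_K(-1)$ has $2$-adic valuation $-1$.
\end{lem}
\begin{proof}
Siegel's formula \cite{Zag76} reads
\[
\zeta_K(-1)=\frac1{30}\sum_{0<b<\sqrt\ell,\ b\text{ odd}}\sigma_1\Bigl(\frac{\ell-b^2}4\Bigr).
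\]
Each number $(\ell-b^2)/4$ is odd, so its divisor sum is odd precisely when it is a square. This happens for exactly one $b$, because $\ell$ is a sum of two squares in exactly one way.
\end{proof}

\begin{prop}\label{PROP:shimura}
There exist a surface $S$, locally free crystals $H_1,H_2$ of rank $2$ on $S$, line subbundles $\omega_i\subset\bar H_i$ and injective morphisms $V\colon H_i\to F^*H_{i+1}$ with the following properties:
\begin{enumerate}
\item $\det\bar H_i$ is trivial, so that $\bar H_i/\omega_i\simeq\omega_i^{-1}$.
\item The image of $V$ is the preimage of $F^*\omega_{i+1}\subset F^*\bar H_{i+1}$.
\item The connections induce an isomorphism $\omega_1^{\otimes2}\oplus\omega_2^{\otimes 2}\to\Omega^1_S$.
\item $\omega_1\otimes\omega_2$ is ample.
\item The intersection number $\omega_1\cdot\omega_2$ is odd.
\end{enumerate}
\end{prop}
\begin{proof}
By Dirichlet's theorem there is a prime $\ell\equiv5\bmod8$ that is a non-residue modulo $p$. There is also a prime $q>p$ with $q\equiv3\bmod8$ and $q\equiv1\bmod\ell$. In $K=\QQ(\sqrt\ell)$ the primes $2$ and $p$ are inert and $q$ splits. Fix a prime $\fq$ over $q$. Let $D$ be the quaternion algebra over $K$ ramified exactly at $(2)$ and $\fq$, and let $\cO_D$ be a maximal order. Denote by $\fQ\subset\cO_D$ the two-sided prime over $\fq$, so that $\cO_D/\fQ\simeq\FF_{q^2}$.

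\emph{The moduli space.} Choose $\delta\in\cO_D$, invertible at $p$, such that $\delta^2\in K$ is totally negative. The positive involution $a^*=\delta^{-1}\bar a\delta$ and the alternating form $\Trd_{D/\QQ}(\delta a\bar b)$ on the $D$-module $D$ define a PEL datum of type C that is unramified at $p$. The associated moduli problem classifies abelian fourfolds with an $\cO_D$-action, a compatible polarization of degree prime to $p$, and a level structure away from $p$. As $D$ is a division algebra, for every sufficiently small level it is represented by a smooth projective $\ZZ_{(p)}$-scheme of relative dimension $2$ \cite[\S5]{Kot92}.

We use the level group of integral similitudes congruent to $1$ modulo $\fQ$. Objects of this level have no nontrivial automorphisms. Indeed, an automorphism $\gamma$ has finite order and acts on the $\fq$-adic Tate module through $1+\fQ\cO_{D,\fq}$. This pro-$q$ group is torsion free, since for $q>3$ no quadratic extension of $\QQ_q$ contains a primitive $q$-th root of unity. So the image of $\gamma-1$ is an abelian variety with $\cO_K$-action whose $\fq$-adic Tate module is zero, and it must vanish. Consequently the moduli space at our level is the quotient of one at small level by a free action of a finite group. It is therefore smooth and projective and carries a universal abelian scheme.

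One of its complex components is $\Gamma\backslash\mathbb H^2$. Here $\Gamma$ is the kernel of reduction modulo $\fQ$ on the group $\cO_D^1$ of units of reduced norm $1$. By smoothness and properness, this component specializes to a connected component $S$ of the fiber over $k$, with the same Chern numbers.

\emph{The crystals.} We have $\cO_D\otimes\ZZ_p\simeq M_2(W(\FF_{p^2}))$, and $*$ is the adjoint involution of a unimodular symmetric form. As $p$ is odd, there is an idempotent $e=e^*$ of rank $1$. Apply $e$ to the contravariant Dieudonn\'e crystal of the universal abelian scheme, and decompose the result under $\cO_K\otimes W\simeq W\times W$. This gives $H_1\oplus H_2$, and the Hodge filtration gives $\omega_1\oplus\omega_2$.

The polarization induces a perfect alternating form on each $H_i$, whence (1). Since $p$ is inert, Frobenius exchanges the two embeddings of $\cO_K$ in $W$, so the Verschiebung maps $H_i$ to $F^*H_{i+1}$. Then (2) is the usual description of its image. Property (3) is the Kodaira--Spencer isomorphism \cite[2.3.5.2]{Lan13}. The determinant of the Hodge bundle is $(\omega_1\otimes\omega_2)^{\otimes2}$, and it is ample \cite[7.2.4.1]{Lan13}. This is (4).

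\emph{The parity.} By (3) we have $c_2(S)=4\,\omega_1\cdot\omega_2$. On the other hand, Shimizu's volume formula (\cite{Shi65}, see also \cite{Sha78}) gives
\[
c_2(S)=[\cO_D^1:\Gamma]\;\zeta_K(-1)\prod_{\mathfrak p\text{ ramified in }D}(N\mathfrak p-1).
\]
By strong approximation, $\cO_D^1/\Gamma$ is the group of elements of norm $1$ in $\FF_{q^2}$, which has order $q+1$. Hence $4\,\omega_1\cdot\omega_2=3(q^2-1)\zeta_K(-1)$. Since $q^2-1\equiv8\bmod16$, Lemma \ref{LEM:zeta} gives (5).
\end{proof}

For example, if $p=3$ one can take $\ell=5$ and $q=11$, and then $\omega_1\cdot\omega_2=3$.

By (3) the canonical class of $S$ is divisible by $2$, so $S$ is even. By (2) the map $V$ induces a horizontal surjection $\bar V\colon\bar H_i\to F^*\omega_{i+1}$. Its restriction to $\omega_i$ is the \emph{partial Hasse invariant}
\[
h_i\in\Ho^0(S,\omega_{i+1}^{\otimes p}\otimes\omega_i^{-1}).
\]
Let $Z_i$ be its zero scheme. We call the irreducible components of $Z_1$ and $Z_2$ the \emph{supersingular curves}. Their description is well known \cite{BG99}, \cite{TX16}. We derive what we need from Proposition \ref{PROP:shimura}.

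\begin{lem}\label{LEM:curves}
The scheme $Z_i$ is the disjoint union of an odd number of smooth rational curves. Each of these curves $C$ satisfies
\[
\omega_i\cdot C=p,\qquad\omega_{i+1}\cdot C=-1,\qquad C^2=-2p,
\]
and $\bar H_{i+1}|_C$ is trivial. Moreover, the class of $Z_1+Z_2$ is divisible by $2$ in $\Pic(S)$.
\end{lem}
\begin{proof}
Let $w$ and $v$ be local generators of $\omega_i$ and $\omega_{i+1}$, and write $\bar V(w)=h\,F^*v$. As $F^*v$ is horizontal, $\bar V(\nabla w)=F^*v\otimes dh$. At a zero of $h$ the kernel of $\bar V$ is $\omega_i$, and $\nabla w$ is nonzero modulo $\omega_i$ by (3). So $dh\neq0$ there, and $Z_i$ is a smooth divisor.

On a component $C$ the map $\bar V$ induces $\omega_i^{-1}\simeq\omega_{i+1}^{\otimes p}$. Put $m=-\omega_{i+1}\cdot C$. Then $\omega_i\cdot C=pm$, and (4) forces $m>0$. We get $C^2=Z_i\cdot C=-2pm$ and $K_S\cdot C=2(p-1)m$. Adjunction gives $2g(C)-2=-2m$, so $g(C)=0$ and $m=1$. The number of components is therefore
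\[
-\omega_{i+1}\cdot Z_i=\omega_1\cdot\omega_2-p\,(\omega_{i+1}\cdot\omega_{i+1}).
\]
It is odd by (5), because $S$ is even.

The bundle $\bar H_{i+1}|_C$ is an extension of $\cO(1)$ by $\cO(-1)$, so it is $\cO(a)\oplus\cO(-a)$ with $a\in\{0,1\}$. It has a connection, and hence so has each summand. This implies $p\mid a$, so $a=0$. Finally, $\cO_S(Z_1+Z_2)\simeq(\omega_1\otimes\omega_2)^{\otimes(p-1)}$.
\end{proof}

\section{Contracting the supersingular curves on a cover}\label{SEC:cover}

The union of the supersingular curves is an ample divisor, so it cannot be contracted on $S$. In this section we lift these curves to disjoint $(-1)$-curves whose contraction is an even surface (Theorem \ref{THM:cover}). That surface will be a hypersurface in the projective spectrum of the ring of modular forms
\[
R=\bigoplus_{(a,b)\in\ZZ^2}\Ho^0(S,\omega_1^{\otimes a}\otimes\omega_2^{\otimes b}).
\]
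This is the ring of functions on the $\Gm^2$-torsor $T\to S$ attached to $\omega_1,\omega_2$, so it is a normal domain. As $\omega_1\otimes\omega_2$ is ample, $T$ is an open subscheme of $\Spec R$.

Put $\cN_i=\omega_i\otimes\omega_{i+1}^{\otimes p}$. It has degree $0$ on the components of $Z_i$, and in additive notation
\begin{equation}\label{EQ:nef}
(p+1)\cN_i=2p(\omega_1+\omega_2)+(p-1)Z_i .
\end{equation}
By \cite[2.3]{Art62} the components of $Z_i$ can be contracted by a birational morphism $\pi_i\colon S\to S_i$ onto a normal projective surface. Let $C$ be such a component and $\cL$ a line bundle with $\cL\cdot C\geq0$. Then $\Ho^1(C,\cL(-rC))=0$ for all $r\geq0$. By the theorem on formal functions, sections of $\cL|_C$ extend over a neighborhood of $\pi_i(C)$. In particular, $\cN_i$ descends to a line bundle on $S_i$. That bundle is ample by \eqref{EQ:nef} and Nakai's criterion. Fix an odd $n>0$ such that $\cN_1^{\otimes n}$ and $\cN_2^{\otimes n}$ are globally generated.

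\begin{lem}\label{LEM:finite}
The ring $R$ is finite over the subalgebra $R'$ generated by $h_1$, $h_2$ and the sections of $\cN_1^{\otimes n}$ and $\cN_2^{\otimes n}$. If $I\subset R$ is the ideal generated by the sections of $\cN_1^{\otimes n}$ and $\cN_2^{\otimes n}$, then $\dim R/I\leq1$.
\end{lem}
\begin{proof}
The ring $R''=\bigoplus_{a,b\geq0}\Ho^0(S,\cN_1^{\otimes na}\otimes\cN_2^{\otimes nb})$ is the section ring of the globally generated bundle $\cO(1)$ on $\PP(\cN_1^{\otimes n}\oplus\cN_2^{\otimes n})$. So it is finite over the subalgebra generated in degree $1$.

Let $f\neq0$ be a form of weight $(a,b)$. The corresponding line bundle has degree $d_1=pa-b$ on the components of $Z_1$ and degree $d_2=pb-a$ on those of $Z_2$. Moreover, $(p^2-1)(a,b)$ is the weight of $\cN_1^{\otimes d_2}\otimes\cN_2^{\otimes d_1}$. So if $d_1,d_2\geq0$, then a power of $f$ lies in $R''$.

If $d_i<0$, we divide by the Hasse invariant, as in \cite{DK17}. Since $C^2=-2p$, the form $f$ vanishes to order $\geq-d_i/2p$ along every component $C$ of $Z_i$. Thus $f^{2p}=h_i^{-d_i}f'$, where $f'$ is a section of a power of $\cN_i$. The exponent is nonnegative by \eqref{EQ:nef}, so a power of $f'$ lies in $R''$.

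Hence $R$ is integral over $R'$. It is finite over $R'$ because it lies in the finitely generated field $k(T)$. Finally, $R/I$ is finite over $k[h_1,h_2]$. A power of $h_1h_2$ lies in $R''$ and has positive degree there, so $h_1h_2$ is nilpotent modulo $I$.
\end{proof}

We grade $R$ by giving forms of weight $(a,b)$ the degree $a+2b$. Let $\delta_i$ be the degree of $h_i$, and $\nu_i$ the degree of a section of $\cN_i$. Then
\[
(\delta_1,\nu_1)=(2p-1,\,2p+1),\qquad(\delta_2,\nu_2)=(p-2,\,p+2).
\]
These numbers are positive and odd, and $\delta_i$ is prime to $\nu_i$. By Lemma \ref{LEM:finite}, $Y=\Proj R$ is a normal projective threefold. It contains the open subset $P^\circ=T/\Gm$, which is the $\Gm$-torsor over $S$ attached to $\omega_1^{\otimes2}\otimes\omega_2^{-1}$.

\begin{lem}\label{LEM:threefold}
There is a smooth open subset $P\subset Y$ containing $P^\circ$, with finite complement, such that $P-P^\circ$ is a disjoint union of smooth curves $Y_C$, one for each supersingular curve $C$. They have the following properties:
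\begin{enumerate}
\item If $C\subset Z_i$, then the cone over $Y_C$ is $\Spec k[h_i^{\pm1},u^{\pm1}]$, where $u$ is a generator of $\cN_i$ near $C$.
\item Let $X\subset P$ be a smooth divisor meeting $Y_C$ transversally at a point $x$. Then the projection $X\cap P^\circ\to S$ extends over the exceptional curve of the blow-up of $X$ in $x$, and maps this curve isomorphically onto $C$.
\end{enumerate}
\end{lem}
\begin{proof}
Cover each $S_i$ by small affine open sets that are the nonvanishing loci of sections $s$ of positive powers of $\cN_i$. The corresponding charts $\Spec R[1/s]$ cover $\Spec R-V(I)$. We have $R[1/s]=\Gamma(T|_{S_s},\cO)$, where $S_s=\{s\neq0\}\subset S$. If $S_s$ misses $Z_i$, then $S_s$ is affine and the chart lies in $T$.

Otherwise we may assume that $S_s$ contains exactly one component $C$ of $Z_i$. We may also assume that on $S_s$ the bundle $\cN_i$ has a generator $u$, and that $\cL=\omega_{i+1}^{-1}$ is generated by two sections $y_1,y_2$. Then
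\[
R[1/s]=B[u^{\pm1}],\qquad B=\bigoplus_{m\in\ZZ}\Ho^0(S_s,\cL^{\otimes m}),
\]
and $B$ is a finitely generated domain of dimension $3$. The morphism
\[
\rho=\bigl((y_1:y_2),\pi_i\bigr)\colon S_s\longrightarrow\PP^1\times\Spec B_0
\]
is proper and maps $C$ isomorphically onto $\PP^1\times\{\pi_i(C)\}$, so it is finite. In particular the sets $\{y_j\neq0\}\subset S_s$ are affine. It follows that the complement of $T$ in the chart is $\Gamma_C=V(y_1,y_2)$.

The element $h=h_iu\in B_{-2p}$ has divisor $C$ on $S_s$. Restriction to $C$ therefore gives $B/hB=k[y_1,y_2]$. So the graded ring $B'=B/(y_1,y_2)$ satisfies $B'=k+hB'$. Also $B'_m=0$ for $m\gg0$, since $\rho$ is finite. By descending induction on the degree, $B'$ is spanned by the powers of $h$. As $\dim B'\geq1$, it is the polynomial ring $k[h]$. Thus $\Gamma_C=\Spec k[h_i,u^{\pm1}]$, and the chart is smooth along $\Gamma_C$.

The locus $\Gamma_C$ lies over $\pi_i(C)$, so it depends only on $C$, and the loci for distinct components of $Z_i$ are disjoint. The same holds for a component of $Z_1$ and one of $Z_2$. Indeed, if $s$ and $s'$ belong to different indices, then $ss'$ is a section of an ample bundle by Nakai's criterion, so the two charts intersect inside $T$.

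Let $Y_C\subset Y$ be the image of $\Gamma_C\cap\{h_i\neq0\}$, and let $P$ be the union of $P^\circ$ and all $Y_C$. The complement of $P$ consists of the finite set $\Proj R/I$ and one point for each $C$. Near every point over $P$ there are homogeneous units of coprime degrees. So the cone over $P$ is a $\Gm$-torsor, and $P$ is smooth. This proves everything except (2).

For (2), choose a section of this torsor near $x$. Under it, $y_1,y_2$ pull back to a regular system of parameters of $\cO_{X,x}$. So the composite of the projection with $\rho$ extends to the blow-up, and it maps the exceptional curve isomorphically onto $\PP^1\times\{\pi_i(C)\}$. Since $\rho$ is finite and the blow-up is normal, the projection itself extends, and it has the stated property.
\end{proof}

To control line bundles on a hypersurface of $Y$ we use Ji's Noether--Lefschetz theorem \cite{Ji24}, which holds in every characteristic. We need the following part of it. \emph{Let $Y\subset\PP^N$ be a normal projective threefold over an uncountable algebraically closed field, and let $X$ be its intersection with a very general hypersurface of degree $\geq6$. Then the cokernel of $\Cl(Y)\to\Cl(X)$ is a torsion group.}

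\begin{thm}\label{THM:cover}
Suppose that $k$ is uncountable. Then there exist an even surface $X$, a finite subset $\Sigma\subset X$ with blow-up $\tilde X\to X$, and a morphism $g\colon\tilde X\to S$ such that:
\begin{enumerate}
\item For each $x\in\Sigma$, the morphism $g$ maps the exceptional curve $E_x$ isomorphically onto a supersingular curve $C_x$.
\item Each supersingular curve equals $C_x$ for an odd number of points $x\in\Sigma$.
\end{enumerate}
\end{thm}
\begin{proof}
The generators of $R'$ have odd degrees. Let $d$ be a sufficiently large odd common multiple of these degrees. Then $\cO_Y(d)$ is invertible and $R_d$ defines an embedding $Y\subset\PP^N$. Let $X\subset Y$ be cut out by a very general hypersurface of degree $7$, with equation $f\in R_{7d}$. By Bertini's theorem, $X$ is a smooth connected surface contained in $P$, and it meets the curves $Y_C$ transversally. Put $\Sigma=X-P^\circ$. Then Lemma \ref{LEM:threefold} provides $g$ and property (1).

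\emph{Counting points.} Let $C\subset Z_i$. A form of pure weight restricts on $\Gamma_C$ to a multiple of a monomial $h_i^au^b$ with $a\geq0$, or to zero. If the multiple is nonzero, then $b\geq0$. Indeed, as in Lemma \ref{LEM:finite} the form is divisible by $h_i^a$, and the quotient is a nonzero section of $\cN_i^{\otimes b}$. Since $\delta_i$ and $\nu_i$ are coprime divisors of $d$, the restriction of $f$ is a binary form of degree $7d/\delta_i\nu_i$ in $h_i^{\nu_i}$ and $u^{\delta_i}$. Its two extreme coefficients are nonzero for general $f$, because $R_d$ contains a power of $h_i$ and a section of a power of $\cN_i$ that does not vanish on $C$. Hence $X\cap Y_C$ consists of $7d/\delta_i\nu_i$ points. This number is odd, which proves (2).

\emph{Line bundles coming from $P$.} Let $\cA$ be the restriction to $X$ of a line bundle on $P$. As $\Pic(S)\to\Pic(P^\circ)$ is surjective, the pullback of $\cA$ to $\tilde X$ has the form $g^*\cL(\sum m_xE_x)$ with $\cL\in\Pic(S)$. It has degree $0$ on $E_x$, so $m_x=\cL\cdot C_x$. Using (2) and the evenness of $S$ we find
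\[
\cA^2=\deg(g)\,\cL^2+\sum_{x\in\Sigma}(\cL\cdot C_x)^2\equiv\cL\cdot(Z_1+Z_2)\pmod 2 .
\]
This is even by Lemma \ref{LEM:curves}.

\emph{Arbitrary line bundles.} We have $\Cl(Y)=\Pic(P)$, so the cokernel of $\Pic(P)\to\Pic(X)$ is torsion by Ji's theorem. It remains to show that it has no $2$-torsion. For then an odd power of every line bundle on $X$ comes from $P$, and $X$ is even.

Let $j\colon P\to Y$ be the inclusion. Since $P$ is smooth of dimension $3$, the complex $Rj_*\mu_2[3]$ lies in ${}^pD^{\geq0}$ for the perverse t-structure. As $Y-X$ is affine, Artin's vanishing theorem \cite[4.1.2]{BBD82} gives $\Ho^r_c(Y-X,Rj_*\mu_2)=0$ for $r<3$. Therefore $\Ho^r(P,\mu_2)\to\Ho^r(X,\mu_2)$ is bijective for $r=1$ and injective for $r=2$.

Now suppose that $\cA^{\otimes2}\simeq\cB|_X$ with $\cA\in\Pic(X)$ and $\cB\in\Pic(P)$. By the Kummer sequence and the case $r=2$, the bundle $\cB$ has a square root $\cB'$. By the case $r=1$, the $2$-torsion bundle $\cA^{-1}\otimes\cB'|_X$ comes from $P$. Hence so does $\cA$.
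\end{proof}

\section{Proof of the non-existence of locally free lattices}\label{SEC:proof}

We now pull the crystals of Section \ref{SEC:shimura} back to $\tilde X$ and take their direct images on $X$.

\begin{thm}\label{THM:main}
Let $k$ be an uncountable algebraically closed field of odd characteristic. Then there exist a smooth projective surface $X$ over $k$ and a convergent isocrystal $\cE$ of rank $2$ on $X$, with $F^{2*}\cE\simeq\cE$, such that:
\begin{enumerate}
\item $\lambda(L)$ is odd for every reflexive lattice $L$ of $\cE$. In particular, $\cE$ has no locally free lattice.
\item $X$ is the union of two open subsets on each of which $\cE$ has a locally free lattice.
\end{enumerate}
\end{thm}
\begin{proof}
Take $X$, $\Sigma$ and $g$ as in Theorem \ref{THM:cover}. Write $\Sigma=\Sigma_1\sqcup\Sigma_2$, where $x\in\Sigma_i$ if $C_x\subset Z_i$. Both sets have odd cardinality, by Theorem \ref{THM:cover} and Lemma \ref{LEM:curves}.

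The maps $V$ are isogenies of locally free crystals, so they remain injective after pullback. We obtain locally free crystals
\[
G_1=g^*H_1\ \subset\ G_2=g^*F^*H_2\ \subset\ G_3=g^*F^{2*}H_1
\]
on $\tilde X$. By Proposition \ref{PROP:shimura} the successive quotients are the invertible $\cO_{\tilde X}$-modules
\[
G_2/G_1\simeq g^*\omega_2^{\otimes-p},\qquad G_3/G_2\simeq g^*\omega_1^{\otimes-p^2}.
\]
We claim that the direct images $M_1$, $M_2$ of $G_1$, $G_2$ exist and are reflexive. We check this at each point of $\Sigma$, using Lemma \ref{LEM:curves} and Proposition \ref{PROP:extension}.

If $x\in\Sigma_1$, then $\bar G_2$ is trivial on $E_x$, and $G_2/G_1$ has degree $p$ on $E_x$. So $M_2$ is locally free at $x$, and $M_1$ is reflexive with $\lambda_x(M_1)=p^2$.

If $x\in\Sigma_2$, then $\bar G_1$ and $\bar G_3$ are trivial on $E_x$, and $G_3/G_2$ has degree $p^2$ on $E_x$. So $M_1$ is locally free at $x$, and $M_2$ is reflexive with $\lambda_x(M_2)=p^4$.

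The inclusions $pG_2\subset G_1\subset G_2$ pass to direct images. Hence $M_1\subset M_2$ are adjacent lattices of one isocrystal $\cE$, and
\[
\lambda(M_1)=p^2\,|\Sigma_1|,\qquad\lambda(M_2)=p^4\,|\Sigma_2|
\]
are both odd. The determinant of $\bar M_1$ is trivial on $X-\Sigma$, hence on $X$. Since $X$ is even, Proposition \ref{PROP:parity} gives (1). The lattice $M_i$ is locally free on $X-\Sigma_i$, which gives (2).

It remains to prove convergence. Over $X-\Sigma$, the inclusion $p^2G_3\subset G_1$ defines a morphism $\varphi\colon F^{2*}M_1\to M_1$ whose cokernel is killed by $p^2$. It extends to $X$ because $M_1$ is a direct image. Evaluate $\varphi$ on a lift $A$ and let $Q$ be its cokernel. The support of $p^2Q$ meets $V(p)$ in finitely many points, so it has dimension $\leq1$. Thus $\varphi[1/p]$ is bijective at all primes of height $\leq1$. Its source and target are reflexive, because lifts of Frobenius are flat. Hence it is bijective, and $F^{2*}\cE\simeq\cE$.

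So $\cE\oplus F^*\cE$ is an $F$-isocrystal. Convergent isocrystals form a full subcategory of all isocrystals that is closed under direct summands, and every $F$-isocrystal belongs to it \cite[2.4.2]{Ber96}. Therefore $\cE$ is convergent.
\end{proof}

Uncountability was used only to choose a very general hypersurface. We can dispense with it at the cost of one dimension.

\begin{cor}\label{COR:threefold}
Over every algebraically closed field $k$ of odd characteristic there is a smooth projective threefold with a convergent isocrystal of rank $2$ that has no locally free lattice.
\end{cor}
\begin{proof}
We use the purity theorem of Kedlaya and Shiho \cite[5.1]{Ked22}. It says that removing a closed subset of codimension $\geq2$ from a smooth variety does not change the category of convergent $F$-isocrystals.

By \cite{CP08} there is a projective resolution $Y'\to Y$ that is an isomorphism over $P$. The rational map from $Y'$ to $S$ is defined outside a closed subset of codimension $\geq2$. The $F$-isocrystal $(H_1\oplus H_2)\otimes\QQ$ on $S$ has an action of $W(\FF_{p^2})$ whose eigenspaces are the two summands. By purity its pullback extends to $Y'$, together with this action. Let $\cE'$ be the summand that extends the pullback of $H_1\otimes\QQ$.

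Extend scalars to an uncountable algebraically closed field, and let $X\subset P$ and $\cE$ be as in Theorem \ref{THM:main}. By purity on $X$, applied to the $F$-isocrystals of rank $4$ with their actions, we have $\cE'|_X\simeq\cE$. A locally free lattice of $\cE'$ would therefore pull back to a locally free lattice of $\cE$.
\end{proof}

\begin{rem}
Our method says nothing in characteristic $2$. A reflexive crystal on a surface satisfies $\lambda(F^*M)=p^2\lambda(M)$, and every convergent isocrystal is a Frobenius pullback. So for $p=2$ every convergent isocrystal has a reflexive lattice with even $\lambda$. We also do not know whether Theorem \ref{THM:main} holds for surfaces over $\overline{\FF}_p$.
\end{rem}

\begin{thebibliography}{BBD82}

\bibitem[Art62]{Art62} M.~Artin. Some numerical criteria for contractability of curves on algebraic surfaces. \emph{Amer. J. Math.} 84 (1962), 485--496.

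\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque} 100 (1982).

\bibitem[Ber96]{Ber96} P.~Berthelot. Cohomologie rigide et cohomologie rigide \`a supports propres, premi\`ere partie. Pr\'epublication IRMAR 96-03, 1996.

\bibitem[BG99]{BG99} E.~Bachmat and E.~Z. Goren. On the non ordinary locus in Hilbert--Blumenthal surfaces. \emph{Math. Ann.} 313 (1999), 475--506.

\bibitem[BO78]{BO78} P.~Berthelot and A.~Ogus. \emph{Notes on crystalline cohomology}. Princeton University Press, 1978.

\bibitem[CP08]{CP08} V.~Cossart and O.~Piltant. Resolution of singularities of threefolds in positive characteristic I, II. \emph{J. Algebra} 320 (2008), 1051--1082, and 321 (2009), 1836--1976.

\bibitem[DK17]{DK17} F.~Diamond and P.~L. Kassaei. Minimal weights of Hilbert modular forms in characteristic $p$. \emph{Compos. Math.} 153 (2017), 1769--1778.

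\bibitem[ES18]{ES18} H.~Esnault and A.~Shiho. Convergent isocrystals on simply connected varieties. \emph{Ann. Inst. Fourier} 68 (2018), 2109--2148.

\bibitem[ES19]{ES19} H.~Esnault and A.~Shiho. Chern classes of crystals. \emph{Trans. Amer. Math. Soc.} 371 (2019), 1333--1358.

\bibitem[Gro12]{Gro12} P.~Gross. The resolution property of algebraic surfaces. \emph{Compos. Math.} 148 (2012), 209--226.

\bibitem[Har80]{Har80} R.~Hartshorne. Stable reflexive sheaves. \emph{Math. Ann.} 254 (1980), 121--176.

\bibitem[Ji24]{Ji24} L.~Ji. The Noether--Lefschetz theorem in arbitrary characteristic. \emph{J. Algebraic Geom.} 33 (2024), 567--600.

\bibitem[Ked22]{Ked22} K.~S. Kedlaya. Notes on isocrystals. \emph{J. Number Theory} 237 (2022), 353--394.

\bibitem[Kot92]{Kot92} R.~E. Kottwitz. Points on some Shimura varieties over finite fields. \emph{J. Amer. Math. Soc.} 5 (1992), 373--444.

\bibitem[Lan13]{Lan13} K.-W. Lan. \emph{Arithmetic compactifications of PEL-type Shimura varieties}. Princeton University Press, 2013.

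\bibitem[Lgt75]{Lgt75} S.~G. Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101 (1975), 88--110.

\bibitem[Sha78]{Sha78} I.~H. Shavel. A class of algebraic surfaces of general type constructed from quaternion algebras. \emph{Pacific J. Math.} 76 (1978), 221--245.

\bibitem[Shi65]{Shi65} H.~Shimizu. On zeta functions of quaternion algebras. \emph{Ann. of Math.} 81 (1965), 166--193.

\bibitem[SV04]{SV04} S.~Schr\"oer and G.~Vezzosi. Existence of vector bundles and global resolutions for singular surfaces. \emph{Compos. Math.} 140 (2004), 717--728.

\bibitem[TX16]{TX16} Y.~Tian and L.~Xiao. On Goren--Oort stratification for quaternionic Shimura varieties. \emph{Compos. Math.} 152 (2016), 2134--2220.

\bibitem[Zag76]{Zag76} D.~Zagier. On the values at negative integers of the zeta-function of a real quadratic field. \emph{Enseign. Math.} 22 (1976), 55--95.

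\end{thebibliography}
\end{document}
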